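\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{cond}{Condition}[section]

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\ee{{\rm e}}
\def\Ha{{\mathcal H}}
\def\A{{\mathcal A}}
\def\K{{\mathcal K}}
\def\Pol{{\mathcal P}}
\def\one{{\mathbf 1}}
\def\dist{{\rm dist}}
\def\proof{\noindent\textit{Proof.} }
\def\qed{\hfill$\blacksquare$\bigskip}

\title{Exponential convergence of Gaussian expansions\\ for many-electron wave functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the approximation of bound states of atoms and molecules with $N$ electrons by explicitly correlated Gaussians. We prove that $M$ such functions give the error $O(\exp(-cM^{1/(3N)}))$ in the energy norm, which improves on the known rates of arbitrary algebraic order. The same rate is attained in explicit trial spaces, obtained by multiplying a sparse set of Gaussians by polynomials with restricted angular momenta. As an application, each discrete energy level of a fixed molecule with rational data can be computed to $D$ digits in time polynomial in $D$. The exponent $1/(3N)$ is optimal for trial spaces which are also required to work under small many-body Gaussian perturbations of the potential.
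\end{abstract}

\section{Introduction}

The computation of bound states of atoms and molecules is a basic problem of quantum chemistry. For $N$ electrons and nuclei with charges $Z_1,\dots,Z_K$ at the points $R_1,\dots,R_K\in\R^3$ one looks, in suitable units, for the eigenfunctions $\psi$ of
\begin{equation}\label{ham}
\Ha=-\Delta-\sum_{i,A}\frac{Z_A}{|x_i-R_A|}+\sum_{i<j}\frac1{|x_i-x_j|}\,,
\qquad x=(x_1,\dots,x_N)\in\R^{3N}.
\end{equation}
Many of the most accurate computations for small systems use linear combinations of the {\it explicitly correlated Gaussians}
\begin{equation}\label{ecg}
\exp\Big(-\sum_{i<j}a_{ij}|x_i-x_j|^2-\sum_i a_i|x_i-y_i|^2\Big),
\end{equation}
which were introduced by Boys \cite{Boys} and Singer \cite{Singer} in 1960 (see the survey \cite{Mit}). Their matrix elements are known in closed form. However, the functions \eqref{ecg} are smooth, while $\psi$ has cusps along the intersecting subspaces on which particles meet. So it is not clear how fast the error decreases with the number $M$ of terms.

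For the ground state of hydrogen the answer is classical. Kutzelnigg \cite{Kutz} and Braess \cite{Braess} obtained errors of the form $\exp(-c\sqrt M)$. Further estimates for one-electron Gaussian bases are due to Bachmayr, Chen and Schneider \cite{BCS}. For potentials with isolated point singularities, $hp$ finite elements also converge at a rate of exponential type (Maday and Marcati \cite{MM}).

Less is known for several electrons. Partial wave expansions converge algebraically (Hill \cite{Hill}), and the estimates for sparse tensor product spaces are algebraic too (Yserentant \cite{Ys}). The strongest result known to us is that of Scholz and Yserentant \cite{SY}. They expanded the Coulomb potential and the resolvent of the Laplacian into Gaussians and inserted these expansions into a Neumann series. In this way they showed that products of polynomials and anisotropic Gaussians reach essentially every algebraic order $M^{-r}$. To our knowledge it has remained open, even for helium, whether a rate $\exp(-cM^{\vartheta})$ with some $\vartheta>0$ holds.

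We answer this question for all atoms and molecules. Let $\psi$ belong to an eigenvalue below the essential spectrum in its permutation symmetry class. We show that there is a linear combination $\psi_M$ of $M$ functions \eqref{ecg}, with $a_{ij},a_i\ge0$, such that
\begin{equation}\label{main}
\|\psi-\psi_M\|_{H^1(\R^{3N})}\le C\exp\big(-c\,M^{1/(3N)}\big).
\end{equation}
This is the rate of polynomial approximation of an analytic function on a cube in $\R^{3N}$. Thus neither the cusps nor the unbounded domain reduce the exponent. The constants depend on the molecule and on $\psi$.

Our starting point is an idea of Lanzara, Maz'ya and Schmidt \cite[Section 6]{LMS}, who constructed approximate partitions of unity on scattered nodes. They first represent the target function, up to a small error, by Gaussians which are convenient for the analysis. Then they replace each of these by prescribed nearby Gaussians multiplied by polynomials, estimate the replacement error by a Hermite expansion, and add up the errors. We apply this procedure to $\psi$. The first representation is supplied by the semigroup $\ee^{-t\Ha}$. The prescribed Gaussians are indexed by trees connecting the particles and by a dyadic length for each edge. With polynomials of degree $L$ this gives the error $\ee^{-cL}$ in dimension $O(L^{4N})$. The dimension drops to $O(L^{3N})$ because a large ratio of two consecutive lengths forces a small angular momentum.

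The case $N=1$ illustrates the construction. Here the trial space is spanned by the usual atom-centered orbitals
\[
|x-R_A|^{2r}\,Y_l(x-R_A)\,\ee^{-L4^{\nu}|x-R_A|^2},\qquad
|\nu|\le L,\quad 2r+l\le L,\quad l\le\frac{L}{1+|\nu|}\,,
\]
where $Y_l$ is a homogeneous harmonic polynomial of degree $l$. Its dimension is $O(L^3)$, and it approximates every bound state of one electron in the field of $K$ nuclei with the error $O(\ee^{-cL})$.

Section \ref{S2} represents eigenfunctions by superpositions of correlated Gaussians. In Section \ref{S3} we construct the trial spaces and estimate the error of replacing one Gaussian. The estimate \eqref{main} and the convergence rate of the Rayleigh--Ritz method are proved in Section \ref{S4}. Section \ref{S5} shows that energy levels can be computed in polynomial time. In Section \ref{S6} we prove a matching lower bound for the Kolmogorov widths of a family of perturbed ground states. No lower bound is claimed for a single eigenfunction; as hydrogen shows, symmetries can lead to a faster rate.

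\section{Superpositions of correlated Gaussians}\label{S2}

We work with real functions and write $\|\cdot\|_k$ for the norm of $H^k(\R^{3N})$, so that $\|\cdot\|_0$ is the $L_2$-norm. The corresponding distance is $\dist_k$. The letters $c$, $C$ denote positive constants which may change from line to line.

\subsection{Assumptions}

We put the origin at $R_1$ and add three auxiliary centers $R_{K+1},R_{K+2},R_{K+3}$, the unit coordinate vectors of $\R^3$. An {\it edge} $e$ is either a pair $\{i,j\}$ of electrons, $i<j$, or a pair $(i,A)$ consisting of an electron and a center. Accordingly we set
\[
\ell_e(x)=x_i-x_j\qquad\mbox{or}\qquad \ell_e(x)=x_i-R_A\,,
\]
and denote by $v_e\in\Z^N$ the vector of the coefficients of $x_1,\dots,x_N$ in $\ell_e$. The edges $(i,A)$ with $A>K$ are called {\it auxiliary}, all others {\it physical}.

\begin{defi}\label{adm}{\em
A family $\alpha=(\alpha_e)$ of nonnegative numbers is {\it admissible} if the vectors $b_A=(\alpha_{(i,A)})_{i=1}^N$ satisfy $b_A\le b_1$ componentwise for $A>K$. We put
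\[
q_\alpha=\sum_e\alpha_e|\ell_e|^2,\qquad g_\alpha=\ee^{-q_\alpha},\qquad
Q_\alpha=\sum_e\alpha_ev_ev_e^T .
\]
For $\Lambda\ge1$ let $\A_\Lambda$ be the compact set of admissible $\alpha$ with $\Lambda^{-1}I\le Q_\alpha\le\Lambda I$.}
\end{defi}

Each $g_\alpha$ is a constant multiple of a function \eqref{ecg}. The class of the $g_\alpha$ with admissible $\alpha$ is closed under products and under permutations of the electrons. It contains $\ee^{-s^2|\ell_e|^2}$ for every physical edge. It also contains multiples of shifted isotropic Gaussians. Indeed, for $a>0$ and $y\in[0,1/4]^{3N}$ take
\[
\alpha_{(i,K+m)}=a\,y_{i,m}\quad(m=1,2,3),\qquad
\alpha_{(i,1)}=a\,(1-y_{i,1}-y_{i,2}-y_{i,3}),
\]
and all other $\alpha_e=0$. Then $\alpha$ is admissible, $Q_\alpha=aI$, and
\begin{equation}\label{shift}
\ee^{-a|x-y|^2}=\ee^{ar}g_\alpha(x)\quad\mbox{with}\quad
r=\sum_{i,m}(y_{i,m}-y_{i,m}^2)\in[0,N].
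\end{equation}

\begin{cond}\label{C1}{\em
The operator is $\Ha=-\Delta+V$, where $V$ is invariant under permutations of the electrons and
\[
V=\sum_{e\ {\rm physical}}\frac{\zeta_e}{|\ell_e|}+W,\qquad \zeta_e\in\R .
\]
Here $W=\sum_k c_kg_{\alpha^{(k)}}$ is a finite sum with admissible $\alpha^{(k)}$ and $\sum_k|c_k|\le1$.}
\end{cond}

The operator \eqref{ham} has this form with $W=0$. The term $W$ is needed only in Section \ref{S6}. Hardy's inequality gives
\begin{equation}\label{hardy}
\|Vu\|_0\le C\|u\|_1 .
\end{equation}
Hence $\Ha$ is self-adjoint on $H^2$ and bounded below, and its graph norm is equivalent to $\|\cdot\|_2$ (Kato \cite{Kato}). The constants in these statements depend only on the constant in \eqref{hardy}.

\begin{cond}\label{C2}{\em
$\Pi$ is an orthogonal projection in $L_2$ which is a linear combination of permutations of the electrons. The function $\psi=\Pi\psi\in H^2$ satisfies $\Ha\psi=E\psi$, and $E$ lies below the essential spectrum of the restriction $\Ha_\Pi$ of $\Ha$ to the range of $\Pi$.}
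\end{cond}

To impose the Pauli principle one takes for $\Pi$ the antisymmetrization within each of the two groups of electrons with equal spin.

\subsection{The action of the heat semigroup}

The heat semigroup preserves not only the Gaussian form of $g_\alpha$, but also the signs of the exponents. In the theory of electrical networks this property of Schur complements is known from Kron reduction (see \cite{DB}).

\begin{lemma}\label{heat}
Let $\alpha$ be admissible, $Q_\alpha$ positive definite and $\tau>0$. Then
\[
\ee^{\tau\Delta}g_\alpha=\theta\,\Big(\frac{\det Q_{\alpha'}}{\det Q_\alpha}\Big)^{3/2}g_{\alpha'}\,,
\qquad Q_{\alpha'}^{-1}=Q_\alpha^{-1}+4\tau I,
\]
where $\alpha'$ is admissible and $0<\theta\le1$. Both depend continuously on $\alpha$ and $\tau$.
\end{lemma}

\proof
With $Q=Q_\alpha$ and $\one=(1,\dots,1)^T$ we have
\begin{equation}\label{qform}
q_\alpha(x)=\sum_{i,j}Q_{ij}\,x_i\cdot x_j-2\sum_{i,A}(b_A)_i\,x_i\cdot R_A+\sum_A(\one^Tb_A)|R_A|^2,
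\qquad Q\one=\sum_Ab_A .
\end{equation}
Conversely, a symmetric matrix $Q$ with nonpositive off-diagonal entries and vectors $b_A\ge0$ with $Q\one=\sum b_A$ determine a nonnegative family $\alpha$ for which \eqref{qform} holds.

Let $Y=(I+4\tau Q)^{-1}$. For large $a$ we can write $I+4\tau Q=a(I-B)$, where $B$ has nonnegative entries and $\|B\|<1$. By the Neumann series, $Y$ has nonnegative entries. Put
\[
Q'=YQ=\frac{I-Y}{4\tau}\,,\qquad b_A'=Yb_A .
\]
The off-diagonal entries of $Q'$ are nonpositive, $b_A'\ge0$, $Q'\one=\sum b_A'$, and $b'_A\le b'_1$ for $A>K$. So these data define an admissible $\alpha'$, and $(Q')^{-1}=Q^{-1}+4\tau I$. Evaluating the Gaussian integral we find $\ee^{\tau\Delta}g_\alpha=\theta(\det Y)^{3/2}g_{\alpha'}$ with
\[
\log\theta=4\tau\sum_{A,A'}(b_A^TYb_{A'})\,R_A\cdot R_{A'}-\sum_A\one^T(I-Y)b_A\,|R_A|^2 .
\]
Since $\one^T(I-Y)=4\tau\sum_{A'}b_{A'}^TY$, it follows that
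\[
\log\theta=-2\tau\sum_{A,A'}(b_A^TYb_{A'})\,|R_A-R_{A'}|^2\le0 .
\]
\qed

\subsection{Approximate representation of eigenfunctions}

We denote by $\|\mu\|$ the total variation of a signed measure $\mu$.

\begin{thm}\label{mix}
Assume Conditions {\em\ref{C1}} and {\em\ref{C2}}. For every sufficiently large $\Lambda$ there is a signed measure $\mu$ on $\A_\Lambda$ such that
\begin{equation}\label{mixest}
\|\mu\|\le C\Lambda^N,\qquad
\Big\|\psi-\int g_\alpha\,d\mu(\alpha)\Big\|_1\le C\Lambda^{-c}.
\end{equation}
The constants do not depend on $\Lambda$.
\end{thm}

\proof
The functions $\ee^{-|x-y|^2}$, $y\in[0,1/4]^{3N}$, span a dense subspace of $L_2$. In fact, if $u$ is orthogonal to all of them, then the real analytic function $u*\ee^{-|\cdot|^2}$ vanishes on an open set, whence $u=0$. This span is invariant under $\Pi$.

Let $P$ be the spectral projection of $\Ha_\Pi$ for $(-\infty,E]$. Its rank is finite, so $P\Pi$ maps the span onto the range of $P$. By \eqref{shift} there is therefore a finite linear combination $f=\Pi f$ of functions $g_\alpha$ with $Q_\alpha=I$ such that $Pf=\psi$. The rest of the spectrum of $\Ha_\Pi$ lies in $[E+\delta,\infty)$ for some $\delta>0$. Using the graph norm we obtain
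\begin{equation}\label{gap}
\|\ee^{Et}\ee^{-t\Ha}f-\psi\|_2\le C\ee^{-\delta t},\qquad t\ge0 .
\end{equation}

Next we remove the very narrow Gaussians from the potential. For $\omega\ge1$ let
\begin{equation}\label{cut}
V_\omega=\sum_{e\ {\rm physical}}\frac{2\zeta_e}{\sqrt\pi}\int_0^\omega\ee^{-s^2|\ell_e|^2}ds+W_\omega\,,
\qquad \Ha_\omega=-\Delta+V_\omega\,,
\end{equation}
where $W_\omega$ consists of those terms of $W$ whose exponents are all at most $\omega^2$. The potentials $V_\omega$ satisfy \eqref{hardy} uniformly in $\omega$. Hence $\ee^{-t\Ha}$ and $\ee^{-t\Ha_\omega}$ have norms at most $C\ee^{Ct}$ in $L_2$ and in $H^2$. Each Gaussian omitted from $W$ is at most $\ee^{-\omega^2|\ell_e|^2}$ for some edge $e$. Consequently
\[
|V-V_\omega|\le C\sum_e\big(1+|\ell_e|^{-1}\big)\ee^{-\omega^2|\ell_e|^2}
\le C\omega^{-1/4}\sum_e|\ell_e|^{-5/4}.
\]
The function $|y|^{-5/4}$ belongs to $L_2(\R^3)+L_\infty(\R^3)$. The embedding $H^2(\R^3)\subset L_\infty(\R^3)$, applied in one electron variable, gives $\|(V-V_\omega)u\|_0\le C\omega^{-1/4}\|u\|_2$. By Duhamel's formula the $L_2$-norm of $\ee^{-t\Ha}f-\ee^{-t\Ha_\omega}f$ is at most $C\omega^{-1/4}\ee^{Ct}$. Interpolation with the bound in $H^2$ yields
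\begin{equation}\label{duh}
\|\ee^{-t\Ha}f-\ee^{-t\Ha_\omega}f\|_1\le C\omega^{-1/8}\ee^{Ct}.
\end{equation}

As $V_\omega$ is bounded, $\ee^{-t\Ha_\omega}f$ is the sum of the Dyson series $\sum_{n\ge0}u_n$, where $u_0=\ee^{t\Delta}f$ and
\[
u_n=(-1)^n\int\limits_{\tau_k>0,\ \tau_1+\dots+\tau_n<t}
\ee^{(t-\tau_1-\dots-\tau_n)\Delta}\,V_\omega\ee^{\tau_n\Delta}\cdots V_\omega\ee^{\tau_1\Delta}f\;d\tau .
\]
As in \cite{SY}, we insert the Gaussian expansion of the potential into the series. By \eqref{cut} and Lemma \ref{heat} we get $u_n=\int g_\alpha\,d\mu_n(\alpha)$ with a signed measure $\mu_n$ on the admissible families. Each multiplication adds to $Q_\alpha$ a positive semidefinite matrix of norm at most $C\omega^2$, and $\ee^{\tau\Delta}$ adds $4\tau I$ to $Q_\alpha^{-1}$. Therefore
\begin{equation}\label{supp}
(1+4t)^{-1}I\le Q_\alpha\le(1+Cn\omega^2)I\qquad\mbox{on the support of }\mu_n .
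\end{equation}

To estimate $\mu_n$ we use the weight $w(\alpha)=(\det Q_\alpha)^{-3/2}$. By Lemma \ref{heat} the operator $\ee^{\tau\Delta}$ does not increase the weighted variation $\int w\,d|\mu|$ of the representing measure, and after its application $Q_\alpha^{-1}\ge4\tau I$. A subsequent multiplication by $\ee^{-s^2|\ell_e|^2}$ changes $w$ by the factor
\[
(1+s^2v_e^TQ_\alpha^{-1}v_e)^{-3/2}\le(1+4\tau s^2)^{-3/2}.
\]
The integral of the right-hand side over $s>0$ equals $(4\tau)^{-1/2}$. Multiplication by a Gaussian from $W_\omega$ does not increase $w$. Thus $V_\omega\ee^{\tau\Delta}$ multiplies the weighted variation by at most $C_1(1+\tau^{-1/2})$, with $C_1$ independent of $\omega$. For a sufficiently large fixed $\lambda$ we conclude that
\[
\int w\,d|\mu_n|\le C\ee^{\lambda t}\Big(C_1\int_0^\infty(1+\tau^{-1/2})\ee^{-\lambda\tau}d\tau\Big)^n
\le C\,2^{-n}\ee^{\lambda t}.
\]
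Since $q_\alpha\ge0$, the function $g_\alpha$ is a translate of $\exp(-\sum (Q_\alpha)_{ij}x_i\cdot x_j)$ times a factor at most $1$. So $\|g_\alpha\|_1^2\le C(1+\|Q_\alpha\|)w(\alpha)$. Together with \eqref{supp} this gives
\[
\|\mu_n\|\le C\,2^{-n}(1+n\omega^2)^{3N/2}\ee^{\lambda t},\qquad
\|u_n\|_1\le C\,2^{-n}(1+n\omega^2)^{(3N+1)/2}\ee^{Ct}.
\]
In particular, $\sum_{n>\omega}\|u_n\|_1\le C\omega^{-1}\ee^{Ct}$. In view of \eqref{gap} and \eqref{duh}, the measure $\mu=\ee^{Et}\sum_{n\le\omega}\mu_n$ satisfies
\[
\|\mu\|\le C\omega^{3N}\ee^{C_2t},\qquad
\Big\|\psi-\int g_\alpha\,d\mu\Big\|_1\le C\big(\ee^{-\delta t}+\omega^{-1/8}\ee^{C_2t}\big)
\]
with some $C_2>0$. Choose $\omega=\Lambda^{1/4}$ and define $t$ by $\ee^{C_2t}=\omega^{1/16}$. Then \eqref{mixest} holds, and by \eqref{supp} the support of $\mu$ lies in $\A_\Lambda$ for large $\Lambda$.
\qed

\begin{rem}\label{unif}{\em
For fixed $N$, $R_A$ and $\zeta_e$ the estimates are uniform in $W$ and $\psi$, provided that $E$ stays bounded, $\delta$ is bounded away from zero, and $f$ can be taken as a bounded multiple of one fixed function.}
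\end{rem}

\section{Gaussians with polynomial factors}\label{S3}

We now construct one space of dimension $O(L^{3N})$ which approximates all the functions $g_\alpha$ needed in Theorem \ref{mix}. The constants in this section depend only on $N$ and $R_1,\dots,R_K$.

\subsection{Construction of the trial spaces}

A {\it tree} is an ordered set $T=(e_1,\dots,e_N)$ of physical edges for which $v_{e_1},\dots,v_{e_N}$ are linearly independent. It defines affine coordinates
\[
z=(z_1,\dots,z_N),\qquad z_k=\ell_{e_k}(x)\in\R^3 .
\]
For $S\subset\{1,\dots,N\}$ let $SO(3)$ act by rotating all $z_k$, $k\in S$, simultaneously. A function has {\it $S$-momentum at most $b$} if it contains only irreducible representations of dimension $2l+1$ with $l\le b$. The $j$-fold tensor power of $\R^3$ contains only $l\le j$. So a polynomial of degree at most $b$ in the variables $z_k$, $k\in S$, with invariant coefficients has $S$-momentum at most $b$.

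Let $L$ be a positive integer. A {\it scale} is a vector $\nu\in\Z^N$ with $L\ge\nu_1\ge\dots\ge\nu_N\ge-L$. Let $p$ be the number of its nonnegative entries. The {\it gaps} $\gamma_1,\dots,\gamma_N\in\{0,\dots,L\}$ are the successive decrements of the sequence
\[
\nu_1,\ \dots,\ \nu_p,\ 0,\ \nu_{p+1},\ \dots,\ \nu_N .
\]
We put
\[
a_k=L\,4^{\nu_k},\qquad
S_k=\{1,\dots,k\}\ \mbox{ for }k\le p,\qquad S_k=\{k,\dots,N\}\ \mbox{ for }k>p .
\]

\begin{defi}\label{space}{\em
Let $\Pol_{L,\nu}$ be the space of polynomials in $z$ of degree at most $L$ which have $S_k$-momentum at most $L/(1+\gamma_k)$ for every $k=1,\dots,N$. The space $X_L$ is spanned by the functions
\begin{equation}\label{basis}
P(z)\exp\Big(-\sum_{k=1}^Na_k|z_k|^2\Big),\qquad P\in\Pol_{L,\nu}\,,
\end{equation}
for all trees $T$ and all scales $\nu$.}
\end{defi}

The auxiliary centers do not occur in $X_L$. A permutation of the electrons takes tree coordinates into tree coordinates up to signs, and $z_k\mapsto-z_k$ preserves $\Pol_{L,\nu}$. Hence $\Pi X_L\subset X_L$.

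Bases with several systems of relative coordinates, exponents in geometric progression and coupled spherical harmonics are used in the Gaussian expansion method of few-body physics \cite{HKK}. What matters for our estimates is the relation between the momenta and the gaps.

\begin{lemma}\label{dim}
We have $\dim X_L\le CL^{3N}$.
\end{lemma}

\proof
A polynomial of degree at most $L$ is a sum of products $\prod_k|z_k|^{2r_k}Y_{l_k}(z_k)$ with homogeneous harmonic polynomials $Y_{l_k}$. There are at most $(L+1)^N$ choices of the $r_k$, and rotations act only on the harmonic factors.

Couple the factors with $k\le p$ successively, and prescribe the momenta $J_1,\dots,J_p$ of the sets $S_1,\dots,S_p$. Then $l_1=J_1$. By the Clebsch--Gordan rule $J_k$ arises from $J_{k-1}$ and $l_k$ only if
\[
|J_k-J_{k-1}|\le l_k\le J_k+J_{k-1}\,,
\]
and then with multiplicity one. This leaves at most $2J_{k-1}+1$ values of $l_k$. The final representation has dimension $2J_p+1$. So the subspace with the prescribed momenta has dimension at most $\prod_{k\le p}(2J_k+1)$. The factors with $k>p$ are treated in the same way, in reverse order. Since $\sum_{J\le b}(2J+1)\le(b+1)^2$, we obtain
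\[
\dim\Pol_{L,\nu}\le(L+1)^N\prod_{k=1}^N\Big(1+\frac L{1+\gamma_k}\Big)^2
\le CL^{3N}\prod_{k=1}^N(1+\gamma_k)^{-2}.
\]
A scale is determined by $p$ and its gaps, the series $\sum(1+\gamma)^{-2}$ converges, and the number of trees does not depend on $L$.
\qed

\subsection{Replacement of one Gaussian}

The next lemma plays the role of \cite[Lemma 6.4]{LMS}. There only the center of the Gaussian is changed. We also have to change its quadratic form.

\begin{lemma}\label{herm}
Let $q(u)=u^TBu+2\beta\cdot u+\beta_0$ on $\R^d$, where $B$ is symmetric, $B\le B_0I$, and $q(u)\ge|u|^2$ for all $u$. For every $b\ge0$ there is a polynomial $P$ of degree at most $b$ such that
\[
\big\|\ee^{-q}-P\,\ee^{-|\cdot|^2}\big\|_{L_2}\le C\ee^{-cb},
\]
with constants depending only on $d$ and $B_0$.
\end{lemma}

\proof
The Hermite functions $h_m$, defined by
\[
\sum_m h_m(u)\frac{\zeta^m}{\sqrt{m!}}=\Big(\frac2\pi\Big)^{d/4}\exp\big(-|u|^2+2u\cdot\zeta-\zeta\cdot\zeta/2\big),
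\qquad\zeta\in\mathbb C^d,
\]
form an orthonormal basis of $L_2$. Each $h_m$ is a polynomial of degree $|m|$ times $\ee^{-|u|^2}$. The coefficients $c_m$ of $\ee^{-q}$ have the generating function
\[
F(\zeta)=\sum_mc_m\frac{\zeta^m}{\sqrt{m!}}
=\Big(\frac2\pi\Big)^{d/4}\int\exp\big(-q(u)-|u|^2+2u\cdot\zeta-\zeta\cdot\zeta/2\big)\,du .
\]
For real $\zeta=\xi$ the exponent is at most $-2|u-\xi/2|^2$, so $0<F(\xi)\le C$. The formula for Gaussian integrals shows that
\[
|F(\xi+i\eta)|=F(\xi)\exp\big(|\eta|^2/2-\eta^T(B+I)^{-1}\eta\big)\le C\ee^{\vartheta|\eta|^2/2}
\]
with $\vartheta=1-2/(B_0+1)<1$. Fix $r>1$ with $r^2\vartheta<1$. By the orthogonality of the monomials,
\[
\sum_m|c_m|^2r^{2|m|}=\pi^{-d}\int_{\mathbb C^d}|F(r\zeta)|^2\ee^{-|\zeta|^2}d\xi\,d\eta\le C .
\]
Therefore $\sum_{|m|>b}|c_m|^2\le Cr^{-2b}$.
\qed

\begin{thm}\label{repl}
Let $L$ be sufficiently large and $1\le\Lambda\le2^L$. For every $\alpha\in\A_\Lambda$ there exists $\tilde g_\alpha\in X_L$ such that
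\begin{equation}\label{replest}
\|g_\alpha-\tilde g_\alpha\|_1\le C\Lambda^{C}\ee^{-cL}.
\end{equation}
\end{thm}

\proof
{\it Choice of the tree and the scale.} We use Kruskal's greedy rule \cite{Kr}. The resulting division of the parameter space resembles the Hepp sectors of a Feynman integral \cite{Hepp}.

Go through the physical edges in order of decreasing $\alpha_e$, breaking ties in a fixed way. Keep an edge if $v_e$ is independent of the vectors already kept. This gives a tree $(e_1,\dots,e_N)$. Write $\alpha_k=\alpha_{e_k}$, so that $\alpha_1\ge\dots\ge\alpha_N$. For every edge $e$ we have
\begin{equation}\label{cycle}
\ell_e=\sum_{k=1}^N\sigma_{ek}z_k+d_e\,,\qquad\mbox{where}\quad
\alpha_e\le\alpha_k\ \mbox{ whenever }\ \sigma_{ek}\ne0 .
\end{equation}
For physical edges this follows from the greedy rule. An auxiliary edge $(i,A)$ has the same vector $v_e$ as $(i,1)$ and no larger exponent, so \eqref{cycle} holds for it too. The numbers $\sigma_{ek}$ and the vectors $d_e\in\R^3$ belong to finite sets which do not depend on $\alpha$.

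Clearly $\alpha_1\le\Lambda$. Testing $Q_\alpha\ge\Lambda^{-1}I$ on the vector $\xi$ with $v_{e_k}\cdot\xi=\delta_{kN}$ gives
\[
c\Lambda^{-1}\le\sum_e\alpha_e\sigma_{eN}^2\le C\alpha_N .
\]
Define the integers $\nu_k$ by $a_k\le\alpha_k<4a_k$, where $a_k=L4^{\nu_k}$. For large $L$ they form a scale, because $\Lambda\le2^L$.

We pass to the variables $u_k=\sqrt{a_k}\,z_k$ and write $g=\ee^{-q}$ for $g_\alpha$ in these variables. Until the last step all norms refer to $u$. The edges of the tree give $q\ge|u|^2$. By \eqref{cycle} the quadratic part of $q$ is at most $C|u|^2$. Thus Lemma \ref{herm} applies.

\smallskip
{\it The projections.} Let $P_0$ be the orthogonal projection onto the products of $\ee^{-|u|^2}$ with polynomials of degree at most $L$. It is a spectral projection of $\mathcal N=-\Delta_u+4|u|^2$. For $1\le k\le N$ let $P_k$ be the orthogonal projection onto the functions with $S_k$-momentum at most $L/(1+\gamma_k)$.

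The projection $P_k$ commutes with $\mathcal N$, with the rotations belonging to $S_k$, and with rotations of the other variables. Any two of the sets $S_k$ are nested or disjoint. Hence $P_0,\dots,P_N$ commute with each other, and
\[
\tilde g=P_0P_1\cdots P_Ng
\]
is of the form \eqref{basis}. We claim that
\begin{equation}\label{each}
\|(I-P_k)g\|_0\le C\ee^{-cL},\qquad k=0,\dots,N .
\end{equation}
For $k=0$ this is Lemma \ref{herm}. Let $\gamma_*\ge3$ be a constant to be chosen below. If $\gamma_k<\gamma_*$, then \eqref{each} follows from the same lemma with $b=L/(1+\gamma_*)$.

Suppose next that some edge has $d_e\ne0$ and $\alpha_e>L$. It does not belong to the tree, and \eqref{cycle} implies
\[
q\ge\alpha_e\Big(|\ell_e|^2+\sum_{j:\,\sigma_{ej}\ne0}|z_j|^2\Big)\ge c\,\alpha_e|d_e|^2\ge cL .
\]
Then $g\le\ee^{-cL/2}\ee^{-|u|^2/2}$, and \eqref{each} is trivial. So we may assume that
\begin{equation}\label{small}
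\alpha_e\le L\qquad\mbox{whenever}\quad d_e\ne0 .
\end{equation}

\smallskip
{\it Large gaps.} Fix $k$ with $\gamma=\gamma_k\ge\gamma_*$. Split $\ell_e=\ell_e'+\ell_e''$, where $\ell'_e=\sum_{j\in S_k}\sigma_{ej}z_j$. Then $q=q_0+q_1$ with
\[
q_0=\sum_e\alpha_e\big(|\ell_e'|^2+|\ell_e''|^2\big)\ge|u|^2,\qquad
q_1=2\sum_e\alpha_e\,\ell_e'\cdot\ell_e'' .
\]
The function $q_0$ is invariant under the rotations belonging to $S_k$, and $q_1$ is linear in the variables $z_j$, $j\in S_k$. We show that every edge satisfies
\begin{equation}\label{weak}
\alpha_e\min\big(|\ell_e'|^2,|\ell_e''|^2\big)\le C\,4^{-\gamma}\big(L+|u|^2\big).
\end{equation}
It suffices to consider edges for which neither $\ell_e'$ nor $\ell_e''$ vanishes identically.

Let $k\le p$. Since $\ell_e''\not\equiv0$, either $\sigma_{ej}\ne0$ for some $j>k$, or $d_e\ne0$. By \eqref{cycle} and \eqref{small} we have $\alpha_e<4a_{k+1}$ or $\alpha_e\le L$. In both cases the definition of the gaps gives $\alpha_e\le4^{1-\gamma}a_k$. As $|\ell_e'|^2\le C|u|^2/a_k$, we obtain \eqref{weak}.

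Let $k>p$. Since $\ell_e'\not\equiv0$, we have $\alpha_e\le\alpha_k<4a_k$. The definition of the gaps gives $a_k\le4^{-\gamma}L$ and $a_k\le4^{-\gamma}a_j$ for $j<k$. Now \eqref{weak} follows from
\[
|\ell_e''|^2\le C\Big(1+\sum_{j<k}\frac{|u_j|^2}{a_j}\Big).
\]

Put $\varrho=2^{\gamma/2}$. We apply the inequality $2\varrho st\le s^2/4+4\varrho^2t^2$, where $s$ is the larger and $t$ the smaller of $|\ell_e'|$ and $|\ell_e''|$. By \eqref{weak},
\[
\varrho\,|q_1|\le\frac{q_0}4+C\,2^{-\gamma}\big(L+|u|^2\big)\le\frac{q_0}4+\frac{L+|u|^2}8\,,
\]
provided that $\gamma_*$ is large enough. This fixes $\gamma_*$. With $b=L/(1+\gamma)$, the function $\ee^{-q_0}\sum_{j\le b}(-q_1)^j/j!$ belongs to the range of $P_k$. Moreover,
\[
\Big|g-\ee^{-q_0}\sum_{j\le b}\frac{(-q_1)^j}{j!}\Big|
\le\varrho^{-b}\,\ee^{-q_0+\varrho|q_1|}\le\varrho^{-b}\,\ee^{L/8}\,\ee^{-|u|^2/2}.
\]
For $\gamma\ge3$ we have $b\log\varrho\ge\frac38L\log2\ge L/4$. This completes the proof of \eqref{each}.

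\smallskip
{\it The estimate in $H^1$.} By \eqref{each}, the difference $h=g-\tilde g$ satisfies $\|h\|_0\le C\ee^{-cL}$. The quadratic polynomial $q$ is nonnegative and has a bounded Hessian, so $|\nabla q|^2\le Cq$. Therefore
\[
|\mathcal Ng|\le C(1+q)\ee^{-q}\le C\ee^{-|u|^2/2}.
\]
The orthogonal projection $P_0\cdots P_N$ commutes with $\mathcal N$, and hence
\[
\|\nabla h\|_0^2\le(\mathcal Nh,h)\le\|\mathcal Ng\|_0\,\|h\|_0\le C\ee^{-cL}.
\]
Since $c\Lambda^{-1}\le a_k\le\Lambda$, the return to the variable $x$ changes the $H^1$-norm by a factor at most $C\Lambda^C$.
\qed

\section{Approximation of eigenfunctions}\label{S4}

We combine the two preceding sections. Put $\Lambda_L=\ee^{\kappa L}$ with $0<\kappa<\log2$. By Theorem \ref{repl} we can fix $\kappa$, depending only on $N$ and $R_1,\dots,R_K$, so small that for large $L$
\begin{equation}\label{eps}
\varepsilon_L:=\sup_{\alpha\in\A_{\Lambda_L}}\|g_\alpha-\tilde g_\alpha\|_1\le C\Lambda_L^{-N}\ee^{-cL}.
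\end{equation}

\subsection{Basis functions with polynomial factors}

\begin{thm}\label{T1}
Under Conditions {\em\ref{C1}} and {\em\ref{C2}} the spaces $\Pi X_L$, of dimension $O(L^{3N})$, satisfy
\begin{equation}\label{T1a}
\dist_1(\psi,\Pi X_L)\le C\ee^{-cL}.
\end{equation}
Let $E_1\le\dots\le E_j$ be the lowest eigenvalues of $\Ha_\Pi$, counted with multiplicity, and suppose that they lie below its essential spectrum. Then for large $L$ the $j$-th Rayleigh--Ritz value $E_j(L)$ in $\Pi X_L$ satisfies
\begin{equation}\label{T1b}
0\le E_j(L)-E_j\le C\ee^{-cL}.
\end{equation}
The constants do not depend on $L$.
\end{thm}

\proof
It suffices to consider large $L$. Let $\mu$ be the measure from Theorem \ref{mix} with $\Lambda=\Lambda_L$. The map $\alpha\mapsto\tilde g_\alpha$ is continuous on each of the finitely many Borel sets on which the tree and the scale are constant. So we can define
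\begin{equation}\label{psiL}
\tilde\psi=\int\tilde g_\alpha\,d\mu(\alpha)\in X_L .
\end{equation}
By \eqref{mixest} and \eqref{eps},
\[
\|\psi-\tilde\psi\|_1\le C\Lambda_L^{-c}+\|\mu\|\,\varepsilon_L\le C\ee^{-cL}.
\]
The projection $\Pi$ commutes with $\Delta$ and therefore does not increase the $H^1$-norm. This proves \eqref{T1a}.

Apply \eqref{T1a} to orthonormal eigenfunctions for $E_1,\dots,E_j$. The quadratic form of $\Ha$ is bounded on $H^1$. Hence the Gram matrix and the energy matrix of the approximants differ by $O(\ee^{-cL})$ from $I$ and ${\rm diag}(E_1,\dots,E_j)$, respectively. The min-max principle gives \eqref{T1b}.
\qed

\subsection{Basis functions without polynomial factors}

The polynomial factors can now be removed without increasing the number of terms. This proves \eqref{main}.

\begin{thm}\label{T2}
For every $M$ there exist admissible $\alpha^{(1)},\dots,\alpha^{(M)}$ with positive definite $Q_{\alpha^{(k)}}$, depending only on $M$, $N$ and $R_1,\dots,R_K$, with the following property. For all $\Ha$ and $\psi$ satisfying Conditions {\em\ref{C1}} and {\em\ref{C2}} there are real numbers $c_k$ such that
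\[
\Big\|\psi-\sum_{k=1}^Mc_k\,\Pi g_{\alpha^{(k)}}\Big\|_1\le
\Big\|\psi-\sum_{k=1}^Mc_k\,g_{\alpha^{(k)}}\Big\|_1\le C\exp\big(-c\,M^{1/(3N)}\big).
\]
The constants do not depend on $M$.
\end{thm}

\proof
We may assume that $M$ is large. By Lemma \ref{dim} there is an integer $L\ge cM^{1/(3N)}$ with $\dim X_L\le M$. We use the maximal volume argument known from the theory of reduced bases \cite{Bin}.

Let $P$ be the $H^1$-orthogonal projection onto $X_L$. The vectors $Pg_\alpha$, $\alpha\in\A_{\Lambda_L}$, form a compact set whose span has some dimension $m\le M$. Choose $\alpha^{(1)},\dots,\alpha^{(m)}\in\A_{\Lambda_L}$ such that the parallelepiped spanned by the $Pg_{\alpha^{(k)}}$ has maximal volume. If $m<M$, repeat one of these families. By Cramer's rule, for every $\alpha\in\A_{\Lambda_L}$,
\[
Pg_\alpha=\sum_{k=1}^m\lambda_k(\alpha)Pg_{\alpha^{(k)}}\,,\qquad|\lambda_k(\alpha)|\le1,
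\]
with continuous functions $\lambda_k$. It follows that
\[
\Big\|g_\alpha-\sum_{k=1}^m\lambda_k(\alpha)g_{\alpha^{(k)}}\Big\|_1\le(m+1)\,\varepsilon_L .
\]
Take $\mu$ from Theorem \ref{mix} with $\Lambda=\Lambda_L$, and put $c_k=\int\lambda_k\,d\mu$ for $k\le m$ and $c_k=0$ otherwise. The error is at most
\[
C\Lambda_L^{-c}+CL^{3N}\Lambda_L^N\varepsilon_L\le C\ee^{-cL}.
\]
Applying $\Pi$ does not increase it.
\qed

\begin{rem}{\em
The spaces in Theorems \ref{T1} and \ref{T2} depend neither on the charges nor on the state. The first is explicit, while the second is obtained by a selection. We have not estimated how the constants depend on $N$, so the results concern high accuracy for a fixed molecule.}
\end{rem}

\section{Application to the computation of energy levels}\label{S5}

The functions \eqref{basis} may be almost linearly dependent. The following proof shows that this costs only polynomially many additional digits.

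\begin{thm}\label{T3}
Suppose that the charges and the coordinates of the nuclei in \eqref{ham}, as well as the coefficients of $\Pi$, are rational. Let the $j$-th eigenvalue $E_j$ of $\Ha_\Pi$ lie below the essential spectrum. Then there is an algorithm, depending on these data and on $j$, which for given $D$ computes $E_j$ with an error at most $2^{-D}$ in a number of bit operations polynomial in $D$.
\end{thm}

\proof
Let $\varphi_1,\varphi_2,\dots$ be the $O(L^{4N})$ functions
\[
\Pi\Big(z^m\exp\Big(-\sum_ka_k|z_k|^2\Big)\Big),\qquad|m|\le L,
\]
for all trees and scales. In the proof of Theorem \ref{repl} we have $\|\tilde g\|_0\le C$ in the variable $u$. The polynomial factors of the $h_m$, $|m|\le L$, have coefficients at most $C^L$, and $a_k\le L4^L$. By \eqref{psiL} and \eqref{mixest} we can therefore write $\Pi\tilde\psi=\sum_i\xi_i\varphi_i$ with $|\xi|\le\ee^{CL^2}$.

Fix an integer $E_*$ with $\Ha+E_*\ge1$ and introduce
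\[
G=\big((\varphi_i,\varphi_k)\big),\qquad
B=\big(((\Ha+E_*)\varphi_i,\varphi_k)\big),\qquad\tau=2^{-L^3}.
\]
The $j$-th largest eigenvalue of $(B+\tau I)^{-1}G$ is
\[
\theta_j=\max_{\dim U=j}\ \min_{0\ne\xi\in U}\ \frac{\xi^TG\xi}{\xi^TB\xi+\tau|\xi|^2}\,.
\]
If the minimum over $U$ is positive, then $\xi\mapsto\sum\xi_i\varphi_i$ is injective on $U$. So the min-max principle gives $\theta_j\le(E_j+E_*)^{-1}$. On the other hand, let $U$ be spanned by the coefficient vectors of the approximants of the first $j$ eigenfunctions. As in the proof of \eqref{T1b}, we find for large $L$
\[
\theta_j\ge(E_j+E_*)^{-1}-C\ee^{-cL}-\tau\ee^{CL^2}.
\]
Thus it is enough to compute $\theta_j$ with an error $O(\tau)$ for some $L=O(D)$. Since $0\le G\le B$, errors of norm $\tau^2$ in $G$ and $B$ change each of the quotients by $O(\tau)$. Hence the entries are needed only to $O(L^3)$ binary places.

Each entry is a sum of a bounded number of integrals of the form $\int P\ee^{-q}dx$ and $\int P\ee^{-q}|\ell_e|^{-1}dx$. Here $P$ is a polynomial of degree at most $2L+2$, and $q\ge0$ is a quadratic polynomial with positive definite quadratic part. All coefficients are rational, with bit length polynomial in $L$. The integrals of the first kind are Gaussian moments.

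In those of the second kind we take $y=\ell_e$ as one variable, complete squares and integrate over the other $N-1$ vector variables. As in \cite[Lemma 5.1]{LMS}, the remaining polynomial factor can be written as a differential operator with respect to the center $y_0$ of the Gaussian. It acts on
\[
\int_{\R^3}\frac{\ee^{-a|y-y_0|^2}}{|y|}\,dy=\frac{2\pi}aF_0(a|y_0|^2),\qquad
F_n(r)=\int_0^1t^{2n}\ee^{-rt^2}dt,\qquad F_n'=-F_{n+1}\,.
\]
As $N$ is fixed, this reduces each entry in polynomial time to a sum of polynomially many terms. Each term is a product of a rational number, a power of $\sqrt\pi$, the square root of a rational number, a factor $\ee^{-r}$, and possibly a factor $F_n(r')$. Here $n=O(L)$, the numbers $r,r'\ge0$ are rational, and all rational numbers have polynomial bit length.

These factors can be computed to $D'$ binary places in time polynomial in $D'$ and $L$. For $F_n(r)$ one uses the Taylor series if $r\le C(D'+n)$. Otherwise one extends the integral to $(0,\infty)$, where it is elementary, at the cost of an error $O(\ee^{-(r-n)})$. The factor $\ee^{-r}$ is handled in the same way. Finally, the eigenvalues of the resulting rational matrix are real, and they can be found to the required accuracy in polynomial time from its characteristic polynomial.
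\qed

\section{Optimality of the exponent}\label{S6}

The spaces $X_L$ work simultaneously for all potentials in Condition \ref{C1}. We show that no spaces with this property can have a better exponent.

In this section $\Ha$ is the operator \eqref{ham}. We assume that the bottom $E$ of the spectrum of $\Ha_\Pi$ is an isolated simple eigenvalue, with normalized eigenfunction $\psi$. Let $W$ be as in Condition \ref{C1}, with $\sum|c_k|\le\eta$ for a small fixed $\eta>0$. Then $\|W\|_{L_\infty}\le\eta$. By standard perturbation theory the lowest eigenvalue $E_W$ of $\Ha_\Pi+W$ is simple and uniformly separated from the rest of the spectrum. Its normalized eigenfunction $\psi_W$ can be chosen such that
\begin{equation}\label{pert}
|E_W-E|+\|\psi_W-\psi\|_0\le C\|W\|_{L_\infty}.
\end{equation}
Let $\K$ be the set of all these $\psi_W$, and consider its Kolmogorov widths
\[
d_M(\K)=\inf_{\dim X\le M}\ \sup_{u\in\K}\ \dist_1(u,X),
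\]
where $X$ runs over arbitrary linear subspaces of $H^1$.

\begin{thm}\label{T4}
If $\eta>0$ is sufficiently small, then for all large $M$
\[
\exp\big(-C\,M^{1/(3N)}\big)\le d_M(\K)\le\exp\big(-c\,M^{1/(3N)}\big).
\]
\end{thm}

\proof
Choose a finite combination $f=\Pi f$ of the functions \eqref{shift} with $a=1$ such that $\|f-\psi\|_0\le1/4$. For small $\eta$ we have $(f,\psi_W)\ge1/2$. So $f/(f,\psi_W)$ can be used for $\psi_W$ in the proof of Theorem \ref{mix}. By Remark \ref{unif} the estimate \eqref{T1a} is uniform on $\K$, which gives the upper bound.

For the lower bound let $\dim X\le M$ and $\dist_1(u,X)\le\varepsilon$ for all $u\in\K$, where $\varepsilon>0$. We may assume that $\varepsilon\le\eta^2$. Denote by $F^{\,\rm s}$ the average of a function $F$ over all permutations of the electrons. For admissible $\alpha$ take $W=\sqrt\varepsilon\,g_\alpha^{\,\rm s}$. By \eqref{pert},
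\[
(\Ha-E)\psi_W=(E_W-E-W)\psi_W=(E_W-E)\psi-\sqrt\varepsilon\,g_\alpha^{\,\rm s}\psi+O(\varepsilon)
\quad\mbox{in }L_2 .
\]
The operator $\Ha-E$ is bounded from $H^1$ to $H^{-1}$. Hence the space $X'=(\Ha-E)X+\R\psi$, of dimension at most $M+1$, satisfies
\begin{equation}\label{near}
\dist_{-1}(g_\alpha^{\,\rm s}\psi,X')\le C\sqrt\varepsilon\qquad\mbox{for all admissible }\alpha .
\end{equation}

Put $d=3N$. The set on which no physical $\ell_e$ vanishes is open and connected, and $\psi$ is real analytic there. Thus we can find a closed ball $B(y^0,3\rho)$ in the intersection of this set with $(0,1/4)^d$ on which $\psi$ has no zeros. The electron positions in $y^0$ are distinct. For small $\rho$ the ball is therefore disjoint from its images under nontrivial permutations. Let $\chi$ be a smooth function supported in this ball and equal to $1$ on $B(y^0,2\rho)$.

For large $L$ put $h=\pi\sqrt d/(\rho L)$ and consider the sums
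\[
F(x)=\sum_{y\in h\Z^d\cap B(y^0,\rho)}c_y\,\ee^{-L|x-y|^2},\qquad\sum_yc_y^2=1 .
\]
The number of terms lies between $cL^d$ and $CL^d$. We restrict the Fourier integral to the cube $[-\pi/h,\pi/h]^d$, on which $|\xi|\le\rho L$, and apply Parseval's identity. This gives
\[
\|F\|_{-1}^2=cL^{-d}\int\frac{\ee^{-|\xi|^2/(2L)}}{1+|\xi|^2}\Big|\sum_yc_y\ee^{-iy\cdot\xi}\Big|^2d\xi
\ge cL^{-2}\ee^{-\rho^2L/2}.
\]
In $N!\,\chi F^{\,\rm s}-F$ every Gaussian occurs only at distance at least $\rho$ from its center. Consequently
\[
\|N!\,\chi F^{\,\rm s}-F\|_0\le CL^{d/2}\ee^{-\rho^2L/2},
\]
which is $o(\|F\|_{-1})$ uniformly in the $c_y$. Multiplication by the smooth, compactly supported function $\chi/\psi$ is bounded in $H^{-1}$. So for large $L$
\begin{equation}\label{far}
\|F^{\,\rm s}\psi\|_{-1}\ge c\,\|\chi F^{\,\rm s}\|_{-1}\ge cL^{-1}\ee^{-\rho^2L/4}.
\end{equation}

Now take $L=C_3M^{1/d}$, with $C_3$ so large that the number of terms exceeds $M+1$. Then the $c_y$ can be chosen such that $F^{\,\rm s}\psi$ is orthogonal to $X'$ in $H^{-1}$. By \eqref{shift} with $a=L$ and by \eqref{near},
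\[
\|F^{\,\rm s}\psi\|_{-1}=\dist_{-1}(F^{\,\rm s}\psi,X')\le CL^{d/2}\ee^{NL}\sqrt\varepsilon .
\]
Comparison with \eqref{far} gives $\varepsilon\ge\ee^{-CL}$, which is the lower bound.
\qed

\end{document}
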